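\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\usepackage[ruled,vlined]{algorithm2e}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ex}{\mathop{\mathbf E}\nolimits}
\renewcommand{\Pr}{\mathop{\mathbf{Pr}}\nolimits}
\newcommand{\one}{\mathbf 1}
\newcommand{\resolve}{\textnormal{\textsf{Resolve}}}
\newcommand{\tind}{t_{\mathrm{ind}}}

\title{Deterministic maximal independent set below log-squared space and depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a maximal independent set of an $n$-vertex graph can be found deterministically in $O(\log^2 n/\log\log n)$ space, in the same time on an EREW PRAM with polynomially many processors, and by uniform polynomial-size circuits of depth $o(\log^2 n)$. This improves Luby's $O(\log^2 n)$ bound from 1985 in all three models. Following the \emph{coupling towards the past} method of Feng, Guo, Wang, Wang and Yin, we deduce the status of a vertex in the random greedy process backwards in time, and truncate the deduction so that its outcomes can be enumerated. The main new ingredient is a counting lemma: a $6$-wise independent sample of the vertices preserves the densities of connected subgraphs with far more than six vertices.
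\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

How much memory, or how much parallel time, does it take to break symmetry without randomness? The standard test case is to find a maximal independent set (MIS) in a graph. The greedy algorithm solves this problem, but it is sequential and remembers all of its decisions. Karp and Wigderson \cite{KW85} gave the first algorithm with polylogarithmic parallel time. Soon afterwards, Luby \cite{Lub86} and Alon, Babai and Itai \cite{ABI86} found simple randomised algorithms that remove a constant fraction of the edges in each round. A round needs only pairwise independence, so one can try all of its seeds and keep the best. In this way Luby obtained a deterministic algorithm with $O(\log n)$ rounds, each costing $O(\log n)$ in space, parallel time or circuit depth.

Later work has greatly reduced the number of processors \cite{Har19,GJ26}. To our knowledge, however, no deterministic algorithm for general graphs has improved on the product $O(\log^2 n)$ in any of these three measures. The obstacle is that the graph left by one round depends on the seed of that round. The next round therefore takes a fresh seed, and $\Theta(\log n)$ bits buy only a constant factor of progress. Can a single short seed do more?

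In this paper we show that it can. The idea comes from approximate counting. Feng, Guo, Wang, Wang and Yin \cite{FGWWY23} observed that one variable of a long random process can often be deduced backwards in time from so little information that all possibilities can be enumerated. We apply this to the random greedy algorithm, and obtain a seed of $O(\log n)$ bits that reduces the number of edges by a factor $(\log n)^{\Omega(1)}$.

\subsection{Our contributions}

\subsubsection{The greedy process from a short seed}
Let $G$ have $N$ vertices and maximum degree at most $\Delta$. Mark each vertex with probability $K/\Delta$, and run the greedy algorithm on the marked vertices in a random order. Only $O(N\Delta/K)$ edges survive in expectation. Moreover, the fate of a typical edge can be deduced by inspecting $\mathrm{poly}(K)$ marked vertices. If we forget the names of these vertices, then the deduction has $2^{\mathrm{poly}(K)}$ possible outcomes. This is polynomial in $n$ when $K$ is a small power of $\log n$.

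The names themselves are expensive, since each carries about $\log\Delta$ bits of randomness. We therefore mark in two stages. First we take a $6$-wise independent sample in which the degrees are at most $2^{\mathrm{poly}(K)}$. Inside this sample, $\mathrm{poly}(K)$-wise almost independent marks are cheap.

The difficulty is to justify the first stage. A few sampled vertices determine the entire sample, so the greedy set might dominate the sample and miss the rest of the graph. Our counting lemma (Lemma~\ref{lem:counting}) rules this out. It shows that if the sample has expected degrees at most $m$, then it preserves the density of every connected $k$-vertex pattern up to an error $2^{O(k)}m^{-1/4}$. The independence needed does not grow with $k$. We apply the lemma to every outcome of the deduction and add up the errors.

\subsubsection{Space, time and depth}
Our main result is the following. Table~\ref{tab} compares it with earlier work.

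\begin{theorem}\label{thm:main}
A maximal independent set of an $n$-vertex graph can be computed deterministically
\begin{enumerate}
\item in space $O(\log^2 n/\log\log n)$;
\item in time $O(\log^2 n/\log\log n)$ on an EREW PRAM with polynomially many processors;
\item by logspace-uniform circuits of fan-in two, polynomial size and depth
\[O\left(\frac{\log^2 n\cdot\log\log\log n}{\log\log n}\right).\]
\end{enumerate}
\end{theorem}

\begin{table}[htbp]
\centering
\begin{tabular}{|c|c|c|}
\hline
Deterministic MIS & Reference & Bound\\ \hline\hline
Space & \cite{Lub86}, see also \cite{BRS21} & $O(\log^2 n)$\\
 & \textbf{This work} & $O(\log^2 n/\log\log n)$\\ \hline\hline
EREW time & \cite{KW85} & $O(\log^4 n)$\\
 & \cite{Lub86} & $O(\log^2 n)$\\
 & \textbf{This work} & $O(\log^2 n/\log\log n)$\\ \hline\hline
Circuit depth & \cite{Lub86} & $O(\log^2 n)$\\
 & \textbf{This work} & $O(\log^2 n\log\log\log n/\log\log n)$\\ \hline
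\end{tabular}
\caption{Bounds for general graphs}\label{tab}
\end{table}

The saving is at most a factor $\log\log n$, and whether MIS can be solved in logarithmic space remains open. The hidden constants and the number of processors are large, and we have not tried to optimise them.

\subsubsection{Massively parallel computation}
In the low-space MPC model, every machine stores $n^{\varphi}$ words for a constant $\varphi\in(0,1)$, and may send and receive that many in each round. Czumaj, Davies and Parter \cite{CDP21a,CDP21b} compute an MIS deterministically in $O(\log\Delta+\log\log\log n)$ rounds, which is $O(\log n)$ in general. They use total space $n^{1+\varphi}$. With a larger polynomial total space, we obtain a sublogarithmic number of rounds.

\begin{corollary}\label{cor:mpc}
For every fixed $\varphi\in(0,1)$, an MIS can be computed deterministically in low-space MPC, with polynomially many machines, in $O(\log n\log\log\log n/\log\log n)$ rounds.
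\end{corollary}

\subsection{Connection and comparisons with coupling towards the past}
From \cite{FGWWY23} we take the plan of deducing one variable backwards, truncating at logarithmically many bits, and enumerating the outcomes. There are two differences. For counting, each marginal probability can be computed separately, whereas here all vertices must follow the same run of the process. Also, the applications in \cite{FGWWY23} have bounded degree, so that a step of the deduction reveals $O(1)$ bits. Here a step reveals a vertex. For both reasons the enumeration of outcomes moves into the analysis, and the algorithm enumerates seeds. Yin and Zhang \cite{YZ26} recently went beyond bounded degree in deterministic counting, by a different method that compresses the tree recursion.

\subsection{Other related work}
The backward recursion for greedy MIS is due to Nguyen and Onak \cite{NO08}, and Yoshida, Yamamoto and Ito \cite{YYI12} bounded its average cost. Dalirrooyfard, Makarychev and Mitrovi\'c \cite{DMM24} truncated it and analysed it with a martingale. Its dependency depth was studied in \cite{BFS12,FN18}. Lemma~\ref{lem:ideal} combines ideas from these works to bound size and depth together. Ghaffari \cite{Gha22} gave a randomised local algorithm with $\mathrm{poly}(\Delta)\log n$ queries for every vertex.

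Simulating many rounds on a sparse random subgraph is the approach of Ghaffari and Uitto \cite{GU19}, whose algorithms are randomised. The deterministic sparsification of \cite{CDP21a} serves one round at a time. Our use of the Cauchy--Schwarz inequality follows the theory of quasirandom graphs \cite{CGW89}, and the use of truncated inclusion--exclusion with limited independence follows \cite{EGLNV98}. Finally, the recently announced equality $\mathbf{L}=\mathbf{BPL}$ \cite{Ope26} concerns random bits that are read once. Simulations of the MIS algorithms above read the same bits many times, so it does not apply to them directly.

\section{Preliminaries}

\subsection{Notation and models}
Graphs are simple, $\Gamma(v)$ is the set of neighbours of $v$, and $\log$ has base two. An edge \emph{survives} an independent set $I$ if neither endpoint is in $I$ or adjacent to $I$. Equivalently, $uv$ survives if $\Gamma(u)\cup\Gamma(v)$ is disjoint from $I$.

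Inputs are adjacency matrices. All circuits have fan-in two and polynomial size, and are logspace-uniform. Counting, comparison and Boolean matrix multiplication have circuits of depth $O(\log n)$. We also use two standard facts; see \cite{KR90} for the second.

\begin{proposition}\label{prop:models}
A composition of $t$ logspace maps, whose intermediate results have length $\mathrm{poly}(n)$, can be computed in space $O(t\log n)$. A logspace map can be computed in time $O(\log n)$ on an EREW PRAM with polynomially many processors.
\end{proposition}

\subsection{Small sample spaces}

\begin{proposition}[\cite{ABI86,AGHP92}]\label{prop:spaces}
Identify $\mathbb F_{2^r}$ with $\{0,1\}^r$.
\begin{enumerate}
\item The values of a uniformly random polynomial of degree less than $k$ over $\mathbb F_{2^r}$ are uniform and $k$-wise independent.
\item Let $x,y\in\mathbb F_{2^r}$ be uniform and independent. Any $t$ of the bits $\langle x^i,y\rangle$, $0\le i<M$, are within total variation distance $2^tM/2^r$ of uniform.
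\end{enumerate}
These values can be computed from their seeds in space $O(kr)$ and $O(r+\log M)$, respectively.
\end{proposition}

\section{Derandomisation for maximal independent sets}

The next lemma contains what we need from the greedy process. We prove it in Section~\ref{sec:seed}.

\begin{lemma}\label{lem:core}
There are an absolute constant $K_0$ and a seed length $s(n)=O(\log n)$ with the following property. Let $K\ge K_0$ and $\Delta\le n^2$ be powers of two with $K^{205}\le\log n$. There is an algorithm that takes a graph $G=(V,E)$ with $V\subseteq[n]$ and all degrees less than $\Delta$, together with $\sigma\in\{0,1\}^{s(n)}$, and returns an independent set $I_\sigma$. For uniform $\sigma$,
\begin{enumerate}
\item $\Pr[v\in I_\sigma]\le 2K/\Delta$ for every $v\in V$;
\item the expected number of edges surviving $I_\sigma$ is at most $115|V|\Delta/K$.
\end{enumerate}
The algorithm runs in space $O(\log n)$ and has circuits of depth $O(\log n\log\log K)$.
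\end{lemma}

The second guarantee is useful when the degrees are comparable to $\Delta$. We therefore apply the lemma to many degree classes at once.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\beta$ be the largest power of two such that $K=\beta^9$ satisfies $K^{205}\le\log n$, and let $\kappa=\beta^3$. Then $\log\beta=\Theta(\log\log n)$. We may assume that $n$, and hence $\beta$, is large.

The algorithm runs in phases of ten steps. Each step finds an independent set in the current graph, adds it to the output, and deletes it together with its neighbours. When no edges remain, we add the remaining vertices to the output. The result is an MIS.

Fix a phase. Let $M$ be the number of edges and $d(v)$ the degree of $v$ at its start. Vertices with $d(v)=0$ take no part. The \emph{level} of any other vertex is $\lfloor\log_\kappa d(v)\rfloor$. An edge is \emph{short} if the levels of its endpoints differ by at most one, and \emph{long} otherwise.

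\smallskip\noindent\textbf{Short edges.}
There is one step for each residue $\rho$ modulo $9$. For $i\equiv\rho$, let $G_i$ be the subgraph of the current graph induced on levels $i$ and $i+1$. Let $N_i$ be its number of vertices and let $\Delta_i=\kappa^{i+2}$. These graphs are disjoint, and
\[\sum_{i\equiv\rho}N_i\Delta_i\le\kappa^2\sum_v d(v)=2\kappa^2M.\]
Apply Lemma~\ref{lem:core} to the graphs $G_i$ with pairwise independent seeds, obtaining sets $J_i$. This takes $O(\log n)$ random bits in total. Discard each $v\in J_i$ that has a neighbour in some $J_{i'}$ with $i'>i$. What remains of $\bigcup_i J_i$ is independent.

As $\Delta_{i+9}=K^3\Delta_i$, a vertex of $G_i$ is chosen and then discarded with probability at most
\[\frac{2K}{\Delta_i}\cdot\Delta_i\cdot\frac{2K}{\Delta_{i+9}}=\frac{4}{K\Delta_i}.\]
Discarding it lets at most $\Delta_i^2$ further edges of $G_i$ survive. Hence the expected number of surviving edges of $\bigcup_iG_i$ is at most $119\sum_iN_i\Delta_i/K\le238M/\kappa$. We try all seeds and use the first that minimises this number. Every short edge is either deleted earlier or considered in one of these nine steps.

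\smallskip\noindent\textbf{Long edges.}
The last step is a round of Luby's algorithm at a reduced rate. Mark the current vertices pairwise independently, where $v$ is marked with probability equal to the power of two in $\bigl(\frac1{2\beta d(v)},\frac1{\beta d(v)}\bigr]$. Discard a marked $v$ if it has a marked neighbour $u$ with $d(u)\ge d(v)$. The remaining marked vertices are independent, and a marked vertex is discarded with conditional probability at most $1/\beta$.

Let $S(w)$ be the set of current neighbours $v$ of $w$ with $d(v)\le d(w)/\kappa$. Every long edge joins some $w$ to $S(w)$. If $|S(w)|\ge d(w)/\beta$, then the expected number $\mu$ of marks in $S(w)$ is at least $\kappa/(2\beta^2)=\beta/2$. By Chebyshev's inequality, there are at most $\mu/2$ marks with probability at most $4/\mu\le8/\beta$. By Markov's inequality, at least $\mu/2$ marks are discarded with probability at most $2/\beta$. So such a $w$ remains with probability at most $10/\beta$.

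Whatever the size of $S(w)$, at most $10d(w)/\beta$ edges between $w$ and $S(w)$ therefore survive in expectation. We use the first seed that minimises the number of surviving long edges, which is then at most $20M/\beta$.

\smallskip\noindent\textbf{Cost.}
A phase leaves at most $9\cdot238M/\beta^3+20M/\beta\le M/\sqrt\beta$ edges. Thus $O(\log n/\log\log n)$ phases suffice. Each phase is a logspace map, so the first two claims follow from Proposition~\ref{prop:models}. A circuit treats all seeds and levels in parallel, with the values generated from each seed hard-wired. Computing degrees, counting surviving edges and selecting a seed take depth $O(\log n)$. A phase therefore has depth $O(\log n\log\log K)=O(\log n\log\log\log n)$, which gives the third claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mpc}]
We simulate the circuit, in the spirit of \cite{FW19}. Give each gate a machine that holds a tentative value, and load the input gates correctly. Let $k=\lfloor\frac\varphi2\log n\rfloor$. In one stage, each gate is recomputed from the tentative values of the at most $2^k$ gates reached by unfolding it for $k$ levels, stopping at inputs. By uniformity, the machines can work out these connections locally. The values are delivered in $O(1)$ rounds along broadcast trees of fan-out $n^{\varphi/2}$. After $j$ stages, all gates of depth at most $jk$ are correct.
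\end{proof}

\section{Resolving the greedy process towards the past}\label{sec:resolve}

Let $G=(V,E)$ have $N$ vertices and maximum degree at most $\Delta$. Let $K\ge2$ be a power of two with $\Delta\ge2K$.

\subsection{Backward deduction and truncation}
Suppose that some vertices are \emph{marked}, and that the marked vertices are totally ordered. The \emph{greedy set} is built by scanning them in order and adding each vertex that has no neighbour in the set so far. By induction along the order, Algorithm~\ref{alg:resolve} decides membership in this set.

\begin{algorithm}
\caption{$\resolve(v)$}\label{alg:resolve}
\KwIn{a marked vertex $v$}
\KwOut{$1$ if $v$ is in the greedy set, and $0$ otherwise}
\ForEach{marked neighbour $u$ that precedes $v$, from the earliest to the latest}{
\lIf{$\resolve(u)=1$}{\Return $0$}}
\Return $1$\;
\end{algorithm}

Let $Q=K^5$ and $\ell=25\log^2K$. The \emph{truncated} procedure aborts if it would make more than $Q$ calls in total, or a call at depth more than $\ell$. The initial call is counted and has depth zero. Let $I$ be the set of marked vertices on which the truncated procedure returns $1$. It is a subset of the greedy set, so it is independent however the marks and the order are chosen.

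\begin{lemma}\label{lem:ideal}
Suppose that the vertices are marked independently with probability $K/\Delta$ and ordered uniformly at random. Then the expected number of edges surviving $I$ is at most $109N\Delta/K$.
\end{lemma}

Before proving this, we bound the cost of computing $I$.

\begin{lemma}\label{lem:cost}
Suppose that $N\le n^2$, that the marked vertices induce a graph of maximum degree at most $D$, and that $\ell\log(DQ)=O(\log n)$. Given this graph and the order, $I$ can be computed in space $O(\log n)$, and by circuits of depth $O(\log n\log\ell)$.
\end{lemma}

\begin{proof}
Let \emph{port} $j$ of $v$ lead to the $j$-th earliest marked neighbour that precedes $v$, if there is one. A call is specified by the initial vertex and at most $\ell$ ports. No other stack is needed, because a call that is still running has received only the answer $0$. We recompute the current vertex by following the ports, and keep a counter for the calls. This takes space $O(\log n+\ell\log D+\log Q)$.

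For circuits, compute the Boolean matrix of each port by counting. There are polynomially many sequences of at most $\ell+1$ ports. Balanced matrix products determine, in depth $O(\log n\log\ell)$, which of them can be followed from each vertex. Now process the sequences from the longest to the empty one. For each, compute its answer and its number of calls capped at $Q+1$, where a sequence of length $\ell+1$ has count $Q+1$. This means finding the first child that answers $1$ or has count $Q+1$, and adding up the counts as far as that child. Each of the $\ell+1$ levels takes depth $O(\log(DQ))$.
\end{proof}

\subsection{Analysis of the truncation error}

\begin{proof}[Proof of Lemma~\ref{lem:ideal}]
Give each vertex $v$ a clock that rings once, at an independent exponential time $\tau(v)$ of mean $\Delta$. Define $T$ by $1-\mathrm e^{-T/\Delta}=K/\Delta$, so that $K\le T\le2K$. Mark the vertices with $\tau(v)\le T$ and order them by time.

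At time $s$, call $v$ \emph{waiting} if $\tau(v)>s$. Call it \emph{alive} if, in addition, no neighbour has joined the greedy set. Let $d_s(v)$ be the number of alive neighbours of $v$, which is non-increasing in $s$. An alive vertex $v$ is killed by a neighbour at rate $d_s(v)/\Delta$. Define
\[H_s(v)=\int_0^s\one[v\text{ is alive at time }r]\,\frac{d_r(v)}{\Delta}\,\mathrm dr.\]
Then $\one[v\text{ is alive at time }s]\,\mathrm e^{H_s(v)}$ is a non-negative supermartingale starting at $1$. Doob's maximal inequality gives
\begin{equation}\label{eq:hazard}
\Pr[H_T(v)\ge z]\le\mathrm e^{-z}\quad\text{for all }z\ge0.
\end{equation}
If $v$ is alive at time $s$, then $s\,d_s(v)/\Delta\le H_s(v)$. Since $\Ex H_T(v)\le1$, the expected number of edges surviving the full greedy set is at most $N\Delta/(2T)\le N\Delta/(2K)$.

It remains to count the aborted vertices. Write $v\to u$ if $u\in\Gamma(v)$ and $v$ is alive just before time $\tau(u)$. For marked $v$, this says exactly that $\resolve(v)$ calls $\resolve(u)$. Let $\gamma=\ln Q$, and define recursively
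\begin{align*}
c_s(v)&=1+\one[H_s(v)<\gamma]/\gamma,\\
Y_s(v)&=1+Q\cdot\one[H_s(v)\ge\gamma]+\sum_{u:\ v\to u,\ \tau(u)\le s}c_{\tau(u)}(v)\,Y_{\tau(u)}(u).
\end{align*}
The quantity $Y_s(v)$ does not change after $v$ has ceased to be alive.

Suppose that $v$ is marked and $Y_T(v)\le Q$. Then every vertex in its recursion tree has $H_T<\gamma$. Hence $Y_T(v)$ is the sum of $(1+1/\gamma)^{\mathrm{depth}}$ over all calls. There are thus at most $Q$ calls, each of depth at most $2\gamma^2\le\ell$, and the procedure does not abort.

To bound $Y$, let $\Phi_s$ be the sum of $Y_s(x)$ over all ordered adjacent pairs $(x,w)$ with $x$ waiting and $w$ alive. Initially $\Phi_0\le N\Delta$. By \eqref{eq:hazard}, the jumps of the terms $Q\cdot\one[H_s\ge\gamma]$ add at most $N\Delta$ to $\Phi$ in expectation. The other changes occur when clocks ring, and we account for them pair by pair.
\begin{itemize}
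\item At rate $1/\Delta$, the clock of $x$ rings and $Y(w)$ increases by $c_s(w)Y_s(x)$. The vertex $w$ is the first entry of at most $d_s(w)$ pairs.
\item At rate at least $d_s(w)/\Delta$, the pair $(x,w)$ disappears and its term $Y_s(x)$ is lost.
\end{itemize}
The drift due to $(x,w)$ is therefore at most $Y_s(x)(c_s(w)-1)d_s(w)/\Delta$. If $c_s(w)>1$, then $(1+s)d_s(w)/\Delta\le1+\gamma\le2\gamma$. So in every case this drift is at most $2Y_s(x)/(1+s)$. Consequently
\[\Ex\Phi_s\le2N\Delta+\int_0^s\frac{2\Ex\Phi_r}{1+r}\,\mathrm dr,\]
and Gr\"onwall's inequality gives $\Ex\Phi_s\le2N\Delta(1+s)^2$.

Ringing clocks increase $\sum_vY_s(v)$ at expected rate at most $2\Phi_s/\Delta$. Using \eqref{eq:hazard} again,
\[\Ex\sum_vY_T(v)\le2N+\int_0^T4N(1+s)^2\,\mathrm ds\le2N(1+T)^3.\]
Each waiting vertex rings at rate $1/\Delta$, and its value is final by then. Hence
\[\Ex\sum_{v\text{ marked}}Y_T(v)\le\frac T\Delta\cdot2N(1+T)^3\le\frac{108K^4N}{\Delta}.\]
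By Markov's inequality, at most $108N/(K\Delta)$ marked vertices abort in expectation. Omitting one vertex from the greedy set lets at most $\Delta^2$ further edges survive. The lemma follows.
\end{proof}

\section{Short seeds for local tests}\label{sec:seed}

We now replace the independent marks by marks generated from a short seed. Throughout, $G=(V,E)$ has $N$ vertices and maximum degree at most $\Delta$. Let $L\ge K$ be a power of two, and put
\begin{equation}\label{eq:param}
h=2L^3,\qquad m=2^{h^3},\qquad\delta=m^{-h-1}.
\end{equation}
Assume that $\Delta\ge m$.

\subsection{Labellings and local tests}
A \emph{labelling} is a map $\lambda\colon V\to\{0,1,\dots,L\}$. A vertex is marked if its label is non-zero. In the \emph{ideal labelling} the labels are independent, and each non-zero value has probability $K/(\Delta L)$.

\begin{definition}[two-stage labelling]\label{def:two}
Let $A\subseteq V$ contain the vertices $6$-wise independently, each with probability $q=m/\Delta$. Call $v\in V$ \emph{light} if $|\Gamma(v)\cap A|\le2m$, and let $\Lambda$ be the set of light vertices. Let $\lambda'$ be a random labelling, independent of $A$, whose restriction to any $h$ or fewer vertices is within total variation distance $\delta$ of independent labels that take each non-zero value with probability $K/(mL)$. The \emph{two-stage labelling} equals $\lambda'$ on $A\cap\Lambda$ and $0$ elsewhere.
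\end{definition}

In the two-stage labelling, the marked vertices induce a graph of maximum degree at most $2m$, and
\begin{equation}\label{eq:marginal}
\Pr[v\text{ is marked}]\le q(K/m+\delta)\le2K/\Delta.
\end{equation}

\begin{definition}[local test]
A \emph{local test} is a terminating deterministic procedure started at an ordered pair of adjacent vertices, the \emph{roots}, which it treats as unmarked. Initially only the roots are \emph{seen}. The test may \emph{open} a seen vertex, whereupon all marked neighbours of that vertex become seen. It rejects as soon as two seen non-root vertices have the same label.

The \emph{view} is a pair $(F,X)$. Here $F$ is the subgraph induced on the seen vertices, with the roots named $-1$ and $0$ and the other vertices named by their labels, and $X$ is the set of opened vertices. Each action of the test (open, accept or reject) depends only on its views so far.
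\end{definition}

\begin{theorem}\label{thm:transfer}
Suppose that $L$ exceeds an absolute constant. For any local test, let $\alpha$ and $\widetilde\alpha$ be the expected numbers of accepted ordered pairs under the ideal and the two-stage labelling, respectively. Then $\widetilde\alpha\ge\alpha-N\Delta/L$.
\end{theorem}

We first deduce Lemma~\ref{lem:core} from this theorem.

\begin{proof}[Proof of Lemma~\ref{lem:core}]
Take $L=K^{17}$. For $K\ge16$ we have $h^4=16K^{204}\le\log n$, and in particular $m\le n$.

Suppose first that $\Delta\ge m$. Order the marked vertices of the two-stage labelling by label, break ties by name, and let $I$ be the set defined in Section~\ref{sec:resolve}. Consider the following local test. It opens both roots, and rejects if it sees more than $K^2$ marked vertices. Otherwise it runs the truncated procedure from each of them in the order of labels, opening the argument of every call. It accepts if some run returns $1$. The test opens at most $2+K^2Q\le2K^7$ vertices.

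Generate the ideal labelling from the clocks in the proof of Lemma~\ref{lem:ideal}, by splitting $[0,T]$ into $L$ intervals of equal probability. If the test rejects at an edge that does not survive in that lemma, then one of the following has happened.
\begin{itemize}
\item A root is marked. This has probability at most $2K/\Delta\le2/K$.
\item The roots have more than $K^2$ marked neighbours. By Markov's inequality, this has probability at most $2/K$.
\item Two seen labels coincide. The test exposes at most $2K^7\Delta$ labels, each independent of those exposed before. So this has probability at most $\frac12(2K^7\Delta)^2L\bigl(\frac K{\Delta L}\bigr)^2=2/K$.
\end{itemize}
The expected number of rejected ordered pairs is thus at most $(218+6)N\Delta/K$. By Theorem~\ref{thm:transfer}, it is at most $225N\Delta/K$ under the two-stage labelling. There, an accepted edge with unmarked endpoints does not survive $I$. By \eqref{eq:marginal}, at most $4N\Delta/K$ ordered pairs have a marked endpoint in expectation. So the expected number of edges surviving $I$ is at most $115N\Delta/K$.

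For a general input, replace each vertex by a clique of size $m$, and each edge by a complete bipartite graph. The new graph has $m|V|$ vertices and degrees less than $m\Delta$. Apply the construction above to it with degree bound $m\Delta$, and let $I_\sigma$ be the projection of $I$ to $V$. This set is independent. Summing \eqref{eq:marginal} over the $m$ copies of $v$ gives the first claim. Every edge of $G$ that survives $I_\sigma$ gives $m^2$ edges that survive $I$, which proves the second.

Generate $A$ by the first part of Proposition~\ref{prop:spaces}, with $k=6$. Generate $\lambda'$ by the second part, using $\log(mL/K)\le2h^3$ bits for each vertex. Any $h$ labels use at most $2h^4$ bits, and $\log(1/\delta)\le2h^4$. So $r=O(\log n)$ suffices in both cases. The set $\Lambda$ is found by counting. Finally, $\ell\log(2mQ)=O(h^4)$, so Lemma~\ref{lem:cost} applies with $D=2m$.
\end{proof}

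\subsection{Enumerating the views}
Let $F$ be a connected graph with $k$ vertices, and let $w=(w_i)_{i\in V(F)}$ be real functions on $V$. Define
\[t(F,w)=\frac1{N\Delta^{k-1}}\sum_x\prod_{i\in V(F)}w_i(x_i),\]
where $x$ ranges over the homomorphisms from $F$ to $G$. Define $\tind(F,w)$ in the same way, with $x$ ranging over the \emph{induced embeddings}, namely the injective maps that preserve edges and non-edges. The following counting lemma is proved in Section~\ref{sec:counting}.

\begin{lemma}\label{lem:counting}
Let $m$ be any integer with $16\le m\le\Delta$, let $q$, $A$ and $\Lambda$ be as in Definition~\ref{def:two}, and put $a=\one_A/q$. For each vertex $i$ of $F$, let $a_i$ be either $a$ or the constant $1$, and let $b_i=a_i\one_\Lambda$. Then, with absolute implied constants,
\[|\Ex t(F,b)-t(F,1)|\le2^{O(k)}m^{-1/4},\qquad|\Ex\tind(F,b)-\tind(F,1)|\le2^{O(k^2)}m^{-1/4}.\]
\end{lemma}

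\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Let $\mathcal W$ be the set of final views of accepting runs, over all graphs and labellings. Each is a connected graph on a subset of $\{-1,0,\dots,L\}$ with a set of opened vertices. Hence $|\mathcal W|\le2^{L^2}$ for large $L$.

A \emph{copy} of $W=(F,X)$ is an induced embedding $x$ of $F$ with $\lambda(x_i)=i$ for every non-root $i$. Let $Z(x)$ be the number of marked vertices outside the image of $x$ that have a neighbour in $x(X)$.

An accepting run gives a copy of its final view with $Z(x)=0$. Conversely, take a copy $x$ of some $W\in\mathcal W$ with $Z(x)=0$. Opening a vertex of $x(X)$ reveals exactly the images of its non-root neighbours in $F$. By induction, the run from $(x_{-1},x_0)$ repeats the run that produced $W$. So it accepts, and it determines both $W$ and $x$. The number of accepted pairs is therefore
\[\sum_{W\in\mathcal W}\ \sum_{\text{copies }x\text{ of }W}\one[Z(x)=0].\]

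Let $S_j(W)$ be the expectation of $\sum_x\binom{Z(x)}j$ under the ideal labelling. Let $\widetilde S_j(W)$ be its expectation under the two-stage labelling, with the sum restricted to copies whose roots are light. As $L^3$ is even, the Bonferroni inequalities give
\begin{equation}\label{eq:bonf}
\alpha\le\sum_W\Bigl(S_{L^3}(W)+\sum_{j<L^3}(-1)^jS_j(W)\Bigr),\qquad
\widetilde\alpha\ge\sum_W\sum_{j<L^3}(-1)^j\widetilde S_j(W).
\end{equation}

Suppose that $W$ has $k\le L+2$ vertices. It has at most $N\Delta^{k-1}$ embeddings, and at most $k\Delta$ vertices can contribute to $Z(x)$. Hence
\begin{equation}\label{eq:tail}
\frac{S_{L^3}(W)}{N\Delta}\le\Bigl(\frac KL\Bigr)^{k-2}\frac{(kK)^{L^3}}{(L^3)!}\le\Bigl(\frac{2\mathrm e}L\Bigr)^{L^3}\le2^{-L^3}.
\end{equation}

For $j<L^3$, let $F'$ range over the graphs obtained from $F$ by adding $j$ numbered vertices and edges incident to them, so that each new vertex has a neighbour in $X$. These graphs are connected and have $k+j\le h$ vertices. Take $a_i=1$ at the roots and $a_i=a$ elsewhere. Classifying ordered $j$-tuples by the graph they induce, we obtain
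\begin{align*}
\frac{S_j(W)}{N\Delta}&=\frac1{j!}\sum_{F'}\tind(F',1)\cdot(K/L)^{k-2}K^j,\\
\frac{\widetilde S_j(W)}{N\Delta}&=\frac1{j!}\sum_{F'}\Ex\tind(F',b)\cdot\bigl((K/L)^{k-2}K^j+\theta_{F'}\bigr),\qquad|\theta_{F'}|\le\delta m^{k+j-2}\le\frac1m.
\end{align*}
For the second line, condition on $A$, use the assumption on $\lambda'$, and substitute $\one_{A\cap\Lambda}=(m/\Delta)b_i$ at each non-root $i$.

There are $2^{O(h^2)}$ triples $(W,j,F')$. Each coefficient $(K/L)^{k-2}K^j$ is at most $L^h$, and $\tind(F',1)\le1$. By \eqref{eq:bonf}, \eqref{eq:tail} and Lemma~\ref{lem:counting},
\[\frac{\alpha-\widetilde\alpha}{N\Delta}\le2^{L^2-L^3}+2^{O(h^2)}m^{-1/4}.\]
By \eqref{eq:param}, this is at most $1/L$ for large $L$.
\end{proof}

\section{Proof of the counting lemma}\label{sec:counting}

We change the weights from $b_i$ to $1$, one vertex at a time. The error at a vertex involves up to $k$ sampled vertices, which is too many for $6$-wise independence. One application of the Cauchy--Schwarz inequality turns the part of the pattern containing the other sampled vertices into a tree. On a tree, each error can be bounded using at most six sampled vertices.

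\subsection{Basic estimates}
Let $P(v,y)=\one[vy\in E]/\Delta$. This matrix is symmetric, with row sums at most $1$. Let $f_i=a_i-1$. Then $\Ex f_i(y)=0$, $\Ex f_i(y)^2\le1/q$, $\Ex|f_i(y)|\le2$ and $|f_i|\le1/q$. Recall that $q\Delta=m$.

\smallskip\noindent\textbf{Vertices that are not light.}
For every vertex $y$, every neighbour $v$ of $y$, and all $i,j$,
\begin{equation}\label{eq:heavy}
\Ex[a_j(y)-b_j(y)]\le1/m,\qquad\Ex\bigl[a_i(v)(a_j(y)-b_j(y))\bigr]\le1/m.
\end{equation}
Indeed, given $A\cap\{v,y\}$, the size of $A\cap\Gamma(y)\setminus\{v\}$ has mean and variance at most $m$. It must be at least $2m$ if $y$ is not light. Chebyshev's inequality gives the second bound, and the first follows in the same way without $v$.

\smallskip\noindent\textbf{Averages over a neighbourhood.}
Let $\psi\colon V\to[0,1]$ be a fixed function, and let $g(v)=\sum_yP(v,y)f_j(y)\psi(y)$. For any set $S$ of at most four vertices,
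\begin{equation}\label{eq:var}
\Ex[g(v)^2\mid A\cap S]\le\frac{|\Gamma(v)\cap S|^2}{m^2}+\frac{(P\psi)(v)}m\le\frac2m.
\end{equation}
Indeed, each term with $y\in S$ is at most $1/m$ in absolute value. The other terms are conditionally pairwise independent with mean zero, and their variances sum to at most $\sum_yP(v,y)^2\psi(y)^2/q$.

\smallskip\noindent\textbf{Summing along a tree.}
Fix a spanning tree $\mathcal T$ of a pattern with $k$ vertices, and a non-empty subtree $U$. Say that $w$ has \emph{core} $U$ if
\begin{itemize}
\item $w_i=b_i$ for $i\in U$;
\item $|w_i|\le a+1$ if $i$ is adjacent to $U$ in $\mathcal T$;
\item $w_i=1$ at all other vertices.
\end{itemize}
For such weights, and any $z\in U$ and $v\in V$,
\begin{equation}\label{eq:mass}
\sum_{x:\ x_z=v}\ \prod_{ij\in\mathcal T}P(x_i,x_j)\prod_i|w_i(x_i)|\le3^ka_z(v).
\end{equation}
To see this, root $\mathcal T$ at $z$ and sum from the leaves upwards. A vertex of weight $1$ contributes a factor at most $1$. Any other non-root vertex has its parent in $U$. The parent is then at a light position $u$, or else the term vanishes. So this vertex contributes at most $\sum_yP(u,y)(a(y)+1)\le3$.

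\smallskip\noindent\textbf{Removing a leaf from the core.}
Let $i$ be a leaf of $U$ with neighbour $z\in U$. Suppose that all other vertices on the side of $i$ in $\mathcal T-iz$ have weight $1$. Since $b_i-1=f_i-(a_i-b_i)$, changing $w_i$ to $1$ decreases $t$ by
\[t(F,w[i\gets f_i])-t(F,w[i\gets a_i-b_i]).\]
We call the first term the \emph{fluctuation at $i$}. For the second term, fix $x_z$ and $x_i$ and sum over the other vertices as in \eqref{eq:mass}. By \eqref{eq:heavy}, its expected absolute value is at most
\begin{equation}\label{eq:prune}
\frac{3^k}N\sum_{v,y}P(v,y)\Ex\bigl[a_z(v)(a_i(y)-b_i(y))\bigr]\le\frac{3^k}m.
\end{equation}

\begin{lemma}\label{lem:fluct}
Suppose that $w$ has core $U$, with $|U|\ge2$, and that all weights outside $U$ are $1$. The fluctuation at any leaf of $U$ has expected absolute value at most $2^{O(k)}m^{-1/4}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:counting}]
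Start with core $V(F)$, and remove leaves until one vertex $z$ remains. By \eqref{eq:prune} and Lemma~\ref{lem:fluct}, this changes $\Ex t$ by at most $2^{O(k)}m^{-1/4}$. What remains is $\frac1N\sum_vb_z(v)\rho(v)$ for a fixed function $\rho\colon V\to[0,1]$. By \eqref{eq:heavy}, replacing $b_z$ by $1$ changes its expectation by at most $1/m$. This proves the first bound.

Next consider the homomorphisms with $x_i=x_j$, for fixed $i\ne j$. Sum along a tree rooted at $i$. Only one position is available to $j$, so it contributes a factor at most $1/(q\Delta)=1/m$. Hence non-injective maps contribute at most $k^23^k/m$ to each of $\Ex t(F,b)$ and $t(F,1)$. The first bound therefore also holds for injective homomorphisms. By inclusion--exclusion over the non-edges, $\tind$ is a signed sum of at most $2^{k^2}$ such injective densities, all of connected graphs. The second bound follows.
\end{proof}

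\subsection{Bounding the fluctuation}

\begin{proof}[Proof of Lemma~\ref{lem:fluct}]
Let $i$ be the leaf and $z$ its neighbour in $U$. Deleting the edge $iz$ splits $\mathcal T$ into parts $D\ni i$ and $O\ni z$. Define
\begin{align*}
\nu(x_O)&=\frac1N\prod_{jj'\in\mathcal T[O]}P(x_j,x_{j'})\prod_{j\in O}w_j(x_j),\\
R(x_O)&=\Delta^{-|D|}\sum_{x_D}f_i(x_i)\,\one[x\text{ preserves all edges of }F\text{ that meet }D].
\end{align*}
Here $\nu\ge0$, and $\Ex\sum\nu\le3^k$ by \eqref{eq:mass}. The fluctuation is the sum of $\nu R$ over those $x_O$ that also preserve the non-tree edges inside $O$. By the Cauchy--Schwarz inequality, its expected absolute value is at most $(3^k\Ex\sum\nu R^2)^{1/2}$.

Expanding the square gives $\sum\nu R^2=t(F',w')$. The graph $F'$ consists of the tree $\mathcal T[O]$ and two copies $D,D'$ of $F[D]$, each joined to $O$ as in $F$. The weights on $O$ are unchanged. The two copies $i,i'$ of $i$ have weight $f_i$, and the rest of $D\cup D'$ has weight $1$. So $F'$ has at most $2k$ vertices, and $w'$ has core $U\setminus\{i\}$ in the spanning tree inherited from $\mathcal T$. It suffices to show that
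\begin{equation}\label{eq:goal}
\Ex t(F',w')\le2^{O(k)}m^{-1/2}.
\end{equation}

We remove leaves other than $z$ from this core until it is $\{z\}$. The resulting density is
\[\frac1N\sum_vb_z(v)\sum_{y,y'}P(v,y)P(v,y')f_i(y)f_i(y')\rho(v,y,y')\]
for a fixed function $\rho$ with values in $[0,1]$. For each $v$, the inner sum is a non-negative combination of squares $R(x_O)^2$. We may therefore replace $b_z(v)$ by the larger $a_z(v)$. Only the terms with $y=y'$ then have non-zero expectation, and they contribute at most $1/m$.

It remains to bound the cost of one removal. Let $j\ne z$ be a leaf of the current core, and let $p$ be its neighbour in the core. Let $C\subseteq O$ be the side of $j$ when the tree edge $jp$ is deleted. All vertices of $C\setminus\{j\}$ have weight $1$, so \eqref{eq:prune} applies with $2k$ in place of $k$. We need only bound the fluctuation at $j$.

Apart from $jp$, every edge of $F'$ leaving $C$ goes to $D\cup D'$. Given the positions of $D\cup D'$, let $\psi(y)$ be $\Delta^{1-|C|}$ times the number of maps $x_C$ with $x_j=y$ that preserve the edges inside $C$ and from $C$ to $D\cup D'$. Then $0\le\psi\le1$, and $\psi$ does not depend on $A$. Summing over $x_C$ produces the factor $g(x_p)$, where $g=P(f_j\psi)$. There are two cases.

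\smallskip\noindent\textbf{Case 1: no edge joins $C$ to $D\cup D'$.}
Then $\psi$ is a single fixed function. Apply \eqref{eq:mass} to $F'-C$ rooted at $p$, and \eqref{eq:var} with $S=\{v\}$. The expected absolute value of the fluctuation is at most
\[\frac{3^{2k}}N\sum_v\Ex\bigl[a_p(v)|g(v)|\bigr]\le3^{2k}\sqrt{2/m}.\]

\smallskip\noindent\textbf{Case 2: some edge joins $C$ to $D\cup D'$.}
Now $\psi$ varies with the positions of $D\cup D'$, but it has small total mass. The endpoint in $C$ of the joining edge has at most $\Delta$ possible positions. Following the tree from it, so does each further vertex of $C$. Hence
\begin{equation}\label{eq:psi}
\sum_y\psi(y)\le\Delta.
\end{equation}

Take absolute values, and drop the constraints from non-tree edges that do not meet $C$. Fix the positions $\omega$ of $\{z\}\cup D\cup D'$, with $x_z$ light. Summing over the rest of $O\setminus C$ defines a measure $\mu$ on the position of $p$. As in \eqref{eq:mass}, its total mass is at most $3^k$. If $p=z$, it is supported on $x_z$. Otherwise $\mu(v)\le3^ka_p(v)/\Delta$, because $p$ at position $v$ contributes a factor at most $a_p(v)/\Delta$. In either case, the Cauchy--Schwarz inequality gives
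\[\sum_v\mu(v)|g(v)|\le3^k\sqrt{\Xi_\omega},\qquad\text{where }\ \Xi_\omega=g(x_z)^2+\frac1\Delta\sum_va_p(v)g(v)^2.\]
So the absolute value of the fluctuation is at most $3^k\sum_\omega\pi(\omega)\sqrt{\Xi_\omega}$, where the sum is now over all $\omega$ and
\[\pi(\omega)=\frac1Na_z(x_z)\,|f_i(x_i)|\,|f_i(x_{i'})|\prod_{uu'}P(x_u,x_{u'}).\]
The product is over the tree edges inside $\{z\}\cup D\cup D'$. We have $\sum_\omega\Ex\pi(\omega)\le5$, since the terms with $x_i\ne x_{i'}$ contribute at most $4$ and the others at most $1/m$.

For fixed $\omega$, the weight $\pi(\omega)$ is determined by $A\cap S$, where $S=\{x_z,x_i,x_{i'}\}$. Condition on $A\cap S$, and apply \eqref{eq:var} with $S\cup\{v\}$ to each term of $\Xi_\omega$.
\begin{itemize}
\item The term $g(x_z)^2$ contributes at most $2/m$.
\item The terms with $v\in S$ contribute at most $3\cdot\frac1m\cdot\frac2m\le\frac1m$, because $a_p(v)/\Delta\le1/m$.
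\item For $v\notin S$ the conditional mean of $a_p(v)$ is $1$. By \eqref{eq:psi}, these terms contribute at most
\[\frac1\Delta\sum_v\Bigl(\frac{|\Gamma(v)\cap S|^2}{m^2}+\frac{(P\psi)(v)}m\Bigr)\le\frac9{m^2}+\frac1m\le\frac2m.\]
\end{itemize}
Thus $\Ex[\Xi_\omega\mid A\cap S]\le5/m$. By Jensen's inequality, the fluctuation has expected absolute value at most $5\cdot3^k\sqrt{5/m}$.

There are fewer than $k$ removals, so \eqref{eq:goal} holds.
\end{proof}

\section{Concluding remarks}

We have shown that Luby's $O(\log^2 n)$ bound for deterministic MIS is not optimal in space, parallel time or circuit depth. Several questions remain.

\begin{itemize}
\item Can an MIS be found in logarithmic space, or at least in space $O(\log^{2-\varepsilon}n)$? Our analysis treats all local tests alike. A seed of $O(\log n)$ bits produces only polynomially many views, so it cannot imitate every test whose view has superlogarithmic min-entropy. A substantially larger $K$ would have to exploit the greedy process itself.
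\item Trying all seeds takes a large polynomial number of processors. Can time $o(\log^2n)$ be combined with nearly linear work? The same question arises for the total space in Corollary~\ref{cor:mpc}.
\item The factor $\log\log\log n$ in the circuit depth comes from following paths of length $O(\log^2K)$ in the marked graph. We do not know whether it can be removed.
\end{itemize}

\end{document}
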